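\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\bF}{\mathbf F}
\newcommand{\bn}{\mathbf n}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ASL}{\mathrm{ASL}}
\newcommand{\eps}{\varepsilon}

\title{Poisson Statistics for the Phases of Theta Sums\\ in Several Variables}
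\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the values modulo one of a random real polynomial of degree $d\ge2$ in $k\ge3$ integer variables converge to a Poisson process at the scale of their mean spacing. In particular, their gap distribution is exponential. For $d=2$ these values are the phases of a theta sum. The high moments of the process diverge, and we use a rigidity argument instead. A non-Poisson limit could be reconstructed from any half-space, and this would force two independent samples of it to stay close at all large scales with positive probability.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cP_d$ be the space of real polynomials of degree at most $d$ in $k$ variables. For $P\in\cP_2$ and a cut-off function $f$, the theta sum $\sum_{\bn\in\Z^k}f(\bn/N)e^{2\pi iP(\bn)}$ measures how evenly the phases $P(\bn)$ fill $\R/\Z$. We study the same phases at the scale $N^{-k}$ of their mean spacing, through the point measure
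\begin{equation}
\mathcal X_N(P):=\sum_{\bn\in\Z^k}\sum_{m\in\Z}\delta_{(\bn/N,\;N^k(P(\bn)+m))}
\end{equation}
on $\R^{k+1}$. Our main result determines all of its local statistics.

\begin{theorem}[Main Theorem]\label{main}
Let $k\ge3$ and $d\ge2$, and let $P\in\cP_d$ be random with an absolutely continuous law. As $N\to\infty$, $\mathcal X_N(P)$ converges in distribution to the Poisson process of intensity one on $\R^{k+1}$.
\end{theorem}

Let $\Omega\subset\R^k$ be a bounded set of positive measure whose boundary has measure zero. The $K=\#(N\Omega\cap\Z^k)$ points $P(\bn)$, $\bn\in N\Omega$, cut $\R/\Z$ into arcs of lengths $s_1/K,\dots,s_K/K$.

\begin{cor}\label{gaps}
Under the hypotheses of Theorem \ref{main}, for every $s>0$,
\begin{equation}
\tfrac1K\,\#\{j\le K: s_j>s\}\longrightarrow e^{-s}\qquad\text{in probability.}
\end{equation}
\end{cor}

\begin{remark}
Both statements fail for $d=1$, where the limit comes from a random lattice \cite{M00}. They are expected for $k=1,2$, but we do not prove this: our argument uses the group $\SL_{k-1}$. We obtain no rate and no almost sure convergence.
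\end{remark}

Theta sums do not behave like sums of independent terms. With random coefficients they have non-Gaussian limit laws \cite{M99,GMO}, and for certain rational parameters Cellarosi and Osman \cite{CO} bound them by $O(N^{k/2})$ along a whole line of quadratic polynomials. Theorem \ref{main} shows that, for $k\geq 3$, no such structure survives at the scale of the mean spacing.

Poisson statistics for non-linear polynomials modulo one form a well-known instance of the Berry--Tabor conjecture \cite{BT}; see \cite{MY}. For random quadratic polynomials in one variable, Pellegrinotti \cite{P} showed that the first four moments are Poissonian, and Sinai \cite{S} showed that high moments are not. Rudnick and Sarnak \cite{RS} found the pair correlation of $\alpha n^d$ for almost all $\alpha$. Rudnick, Sarnak and Zaharescu \cite{RSZ} obtained exponential gaps for $\alpha n^2$ along subsequences, for a null set of well approximable $\alpha$. Lutsko, Rome and Technau \cite{LRT} recently treated the $\ell$-point correlations when $d>(2\ell)^{4\ell}$. For real values of forms in several variables, correlations are known up to an order bounded in terms of the dimension and degree, see e.g.\ \cite{M03,V,BL}. Full Poisson limits are known for lattice points near random curves with infinitely many parameters \cite{Maj}. We know of no published proof of the exponential gap law for typical polynomials of a fixed degree modulo one.

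The method of moments cannot give Theorem \ref{main}. With probability $N^{-O(1)}$ the coefficients of $P$ are so close to integers that about $N^k$ points fall in a unit box, so all high moments diverge.

Our proof treats a limit of $\mathcal X_N$ as a stationary process of flats in a space of polynomials. This viewpoint, and the idea of Lemma \ref{marks}(ii), come from the work of Davidson and Krickeberg on line processes \cite{HK}. The case $d=1$ corresponds to Kallenberg's counterexample to Davidson's conjecture \cite{K}. From Ratner \cite{R} we take the idea of following two nearby orbits and identifying the direction in which they separate. The combination of affine invariance and random polynomials also appears in the work of Fr\k{a}czyk and Machado \cite{FM} on random subsets of $\Z^k$.

In Section \ref{prelim} we lift the process to the adeles and prove a spectral gap for its Palm measures. In Section \ref{limit} we assume that some limit is not Poisson, and show that its points can then be detected from afar. In Section \ref{rigidity} we deduce that two typical configurations which are close at one large scale are close at the next, after a small projective correction. This leads to a contradiction and proves Theorem \ref{main}. Section \ref{applications} contains applications, including Corollary \ref{gaps}.

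\section{Adelic Preliminaries}\label{prelim}

Let $\A=\R\times\A_f$ be the adeles, with Haar measure giving $[0,1]\times\Zh$ mass one. Fix a prime $p$. Superscripts $\infty$, $f$, $p$ denote real, finite and $p$-adic components. We write points of $\A^{k+1}$ as $z=(u,v)$, where $u=(u_1,\dots,u_k)=(w,u_k)$ and $w\in\A^{k-1}$.

\subsection{The Point Process and its Palm Measures}

Let $G$ be the algebraic $\Q$-group of maps $(u,v)\mapsto(gu,v+P(u))$ with $g\in\ASL_k$ and $\deg P\le d$. Apply a Haar random element of $G(\A)/G(\Q)$ to $\Q^{k+1}$, and then rescale by $(u^\infty,v^\infty)\mapsto(u^\infty/N,N^kv^\infty)$. We obtain a random set
\begin{equation}
\Xi=\{(u,v):u\in L,\ v\in P(u)+\Q_N\},
\end{equation}
whose law we call $\mu_N$. Here $L$ is an affine copy of $\Q^k$ of density $N^k$, and $\Q_N$ is $\Q$ with its real component multiplied by $N^k$. The law $\mu_N$ is invariant under $G(\A)$, and under multiplication of any one coordinate by a non-zero rational.

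Given $L\cong\Q^k$, the coefficients of $P$ are independent and uniform in $\A/\Q_N$. So the values of $P$ at finitely many points are independent and uniform whenever the evaluations at these points are linearly independent on $\cP_d$. Since $d\ge2$, this holds for three distinct points, and for four distinct points which are not collinear.

By the Siegel--Weil mean value theorem \cite{W}, $\Xi$ has intensity $dz$, and its pairs with $u\ne u'$ have intensity $dz\,dz'$. Let $\mu_N^z$ and $\mu_N^{z,z'}$ be the Palm measures, that is, the laws of $\Xi$ given that it contains $z$, or $z$ and $z'$. Up to the action of $G(\A)$ and the rescaling, they are the Haar measures on $H(\A)/H(\Q)$, where $H$ is the stabiliser of one or two rational points. We write $\E^z$ for Palm expectations.

Fix a subsequence along which $\mu_N$ converges to a law $\mu$. Our aim is to prove that $\mu$ is Poisson.

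\begin{lemma}\label{moments}
(i) The first two factorial moment measures of $\mu$ are Haar measure. Moreover $\mu_N^z\to\mu^z$ for all $z$, and $\mu_N^{z,z'}\to\mu^{z,z'}$ for almost all $(z,z')$.

(ii) The $j$-th factorial moment measure of $\mu$ is at most Haar measure on the open set of $j$-tuples whose components $u^\infty$ give independent evaluations on $\cP_2$.
\end{lemma}

\begin{proof}
Condition on the lattice $L$ before rescaling, and let it vary in a compact set. A compact window contains $O(N^{2k+2})$ collinear quadruples of $L$, each of which yields four points of $\Xi$ there with probability $O(N^{-3k})$. As $k\ge3$, the conditional factorial moment measures of order at most four tend to Haar measure. So does that of order $j$ on the set in (ii). Exhausting the space of lattices gives (ii). The unconditional second moment is known exactly, so lattices outside a large compact set contribute little to it. Hence squared counts are uniformly integrable and the Campbell measures converge. By equivariance, so do the Palm measures.
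\end{proof}

\subsection{A Spectral Gap}

Let $K_a$ be the compact group of maps $(w,u_k,v)\mapsto(w,u_k+\ell_1(w),v+\ell_2(w))$, acting at the place $p$ only, where $\ell_1,\ell_2$ are affine with coefficients in $p^{-a}\Z_p$. Let $A_a^z$ and $A_a^{z,z'}$ denote averaging over the subgroup which fixes $z$, or both $z$ and $z'$. Put $A_a=A_a^0$.

\begin{lemma}\label{gap}
Fix a compact open subgroup of $G(\Q_p)$. Let $F$ be invariant under its intersection with the stabiliser of $z$, respectively of $z$ and $z'$. There are $\eps_a\to0$, independent of $N$ and $F$, such that:

(i) $\|A_a^zF-\E^zF\|\le\eps_a\|F\|$ in $L^2(\mu_N^z)$, uniformly for bounded $z^p$.

(ii) If $w^p\ne w'^p$, then $\|A_a^{z,z'}(F-F^*)\|\le\eps_a\|F\|$ in $L^2(\mu_N^{z,z'})$, where $F^*$ is the conditional expectation of $F$ given the restriction of $P$ to the line through $u$ and $u'$.
\end{lemma}

\begin{proof}
Move the points to $0$, or to $0$ and $e_1$. Let $S$ be $\SL_k(\Q_p)$ in case (i), and a copy of $\SL_{k-1}(\Q_p)$ fixing the line pointwise in case (ii). It can be chosen so that the groups we average over exhaust a one-parameter group of transvections in $S$. Let $\mathcal H\subset L^2(H(\A)/H(\Q))$ be the orthogonal complement of the constants, respectively of the functions of the restriction to the line. The action of $S$ on $\mathcal H$ does not depend on $N$.

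We claim that $\mathcal H$ has no almost invariant vectors. Let $I$ be the space of polynomials vanishing at $0$, respectively on the line. It is a sum of non-trivial irreducible representations of $S$. Expand functions in characters of $P$. On the span of the characters which are non-trivial on $I$, the spectral measures of almost invariant vectors would produce an $S$-invariant probability on the projective space of $I^*(\Q_p)$. There is none, since by Furstenberg's lemma \cite{F} such a measure is carried by fixed points. What remains are functions of $L$, tensored in case (ii) with a trivial representation. In case (ii), $L$ ranges over $\ASL_{k-1}(\A)/\ASL_{k-1}(\Q)$, and the same argument removes the non-trivial characters of the translation part. We are left with $L^2_0(\SL_m(\A)/\SL_m(\Q))$ for some $m\ge2$. This has no almost invariant vectors for $\SL_m(\Q_p)$, by property $(\tau)$ \cite{C}.

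If the lemma failed, an ultrapower of $\mathcal H$ would contain a vector with an open stabiliser in $S$ and a non-zero projection to the invariants of the transvection group. By the Howe--Moore theorem \cite{HM}, a vector fixed by a non-compact closed subgroup of $S$ is fixed by $S$. This contradicts the claim.
\end{proof}

By (i), Lemma \ref{moments} and reverse martingale convergence, every $F\in L^1(\mu^z)$ satisfies
\begin{equation}\label{palmerg}
A_a^zF\longrightarrow\E^zF\qquad\mu^z\text{-almost surely.}
\end{equation}

\section{The Limiting Process}\label{limit}

\emph{From now until Theorem \ref{adelic} we assume that $\mu$ is not Poisson.}

\subsection{Test Functionals}

We view $\A_f^2$ as the subgroup of $\A^{k+1}$ with coordinates $(u_k^f,v^f)$. For $s\ge0$, let $\cF_s$ be the set of functionals $F(\Xi)=\exp(-\sum_{z\in\Xi}f(z))$, where $f\ge0$ is smooth (locally constant at the finite places), invariant under $\Zh^2$, and compactly supported in
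\[
\{u_1^\infty>s,\ w^f\in\Zh^{k-1}\}.
\]
We call the support of $f$ the \emph{window} of $F$. Let $\cD_s$ consist of the double differences $F-F\circ\sigma_1-F\circ\sigma_2+F\circ\sigma_1\sigma_2$, where $F\in\cF_s$, $\sigma_1$ translates $v^\infty$, and $\sigma_2$ translates $v^p$. For $F$ in either class put
\begin{equation}
h_N^F(z)=\mu_N^z(F)-\mu_N(F),\qquad h^F(z)=\mu^z(F)-\mu(F).
\end{equation}

The function $h_N^F$ lives on $\A^k\times\A/\Q_N$. By the formula for pairs, centred linear statistics embed $L^2$ of this space isometrically in $L^2(\mu_N)$, and $F\mapsto h^F_N$ is the adjoint map. Thus $\|h_N^F\|_2\le\|F\|_2$. The Palm mean of the count in a compact set is uniformly bounded, so the $h_N^F$ are uniformly equicontinuous. It follows that, for $c>0$,
\begin{equation}\label{cover}
\{|h_N^F|>c\}\text{ is covered by }O_{F,c}(1)\text{ translates of a fixed compact set.}
\end{equation}
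Also $h_N^F\to h^F$ locally uniformly, and $h^F$ vanishes at infinity.

\begin{lemma}\label{onesided}
For every $s$ there is $F\in\cF_s$ with $h^F(0)\ne0$.
\end{lemma}

\begin{proof}
Diagonal symmetries move any smooth $f$ with compact support in $\{u_1^\infty>0\}$ into the class defining $\cF_s$. So if the lemma fails, then $\mu^z=\mu$ on the half-space $\{u_1^\infty>u_1^\infty(z)\}$, for every $z$. Given $f\ge0$ of compact support, let $\Lambda(r)$ be the expectation of $\exp(-\sum_{u_1^\infty>r}f(z))$. Ordering the points by $u_1^\infty$ and telescoping gives
\[
1-\Lambda(r)=\int_{u_1^\infty>r}(1-e^{-f(z)})\Lambda(u_1^\infty)\,dz .
\]
Hence $\Lambda(-\infty)=\exp(-\int(1-e^{-f}))$, and $\mu$ is Poisson.
\end{proof}

Let $\cT$ be the set of $t\in\A_f^2$ such that $h^F(t)=h^F(0)$ for all $F\in\cF_s$. It is a compact group containing $\Zh^2$. It does not depend on $s$, as one sees by stretching $u_1^\infty$ with $\SL_k(\R)$.

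\begin{lemma}\label{separate}
For every $s$ and every neighbourhood $\cO$ of $\cT$ in $\A^{k+1}$, there are $\rho>0$ and a finite vector $\bF$ of elements of $\cD_s$, with $|h^\bF(0)|>4\rho$, such that for large $N$
\[
|h_N^\bF(z)\pm h^\bF(0)|\le4\rho\quad\Longrightarrow\quad z\in\cO\pmod{\Q_N}.
\]
\end{lemma}

\begin{proof}
The values of $h^F(z)$ for $F\in\cD_s$ determine those for $F\in\cF_s$, by letting $\sigma_1,\sigma_2\to\infty$. In particular $h^F(0)\neq0$ for some $F\in\cD_s$. If the lemma fails, a diagonal argument gives points $z_N\notin\cO$ modulo $\Q_N$, and a fixed sign, such that $h_N^F(z_N)\to\pm h^F(0)$ for all $F\in\cD_s$.

Consider the maps $v\mapsto mv$ and $u_k\mapsto mu_k$ for positive integers $m$, and $u_k\mapsto u_k+mu_j$ for $j<k$ and $m\in\Q$. Each fixes $0$ and preserves $\mu_N$, and composition with it maps $\cD_s$ into itself. So it sends $(z_N)$ to a sequence with the same limits. Apply \eqref{cover} to the images for many integers $m$. By pigeonholing, a non-zero integer multiple of each coordinate of $z_N$ is bounded along a subsequence (modulo $\Q_N$, for $v$). Thus we may assume that $z_N\to z$.

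All images of $z$ under these maps lie in a compact set. This forces $w=0$ and $u_k^\infty=v^\infty=0$, so $z\in\A_f^2$. Some image lies in $\Zh^2$, so the sign is $+$. Hence $z\in\cT$, a contradiction.
\end{proof}

\subsection{Detection of Points}

Let $\bF$ and $\rho$ be as in Lemma \ref{separate}, with $\cO$ compact. Let $C_\bF(\Xi)$ count the points in a small compact neighbourhood of the windows of $\bF$. Say that $\Xi$ \emph{detects} $z$ if
\[
\limsup_{a\to\infty}|A_a\bF(\Xi-z)-h^\bF(0)|\le\rho\quad\text{and}\quad\sup_aA_aC_\bF(\Xi-z)<\infty.
\]
By \eqref{palmerg}, $\Xi$ almost surely detects each of its own points. The next result is a converse.

\begin{prop}\label{detect}
For $\mu$-almost every $\Xi$ and every $z$ detected by $\Xi$, there is a point of $\Xi$ in $z+\cO$ with the same $w^p$ as $z$.
\end{prop}

Put $\theta=p^{-a(k-1)}$. Let $F$ be a component of $\bF$ and let $h=h_N^F$. Given $L$, expand $F$ in characters of $P$. These are indexed by rational linear functionals $\kappa$ on polynomials; put $\tau=\kappa(1)$. As $F$ is a difference in $v^p$, only $\kappa$ with $|\tau|_p\gg1$ occur. Each has a \emph{centre} $u\in L$, defined by $\kappa(\ell)=\tau\ell(u)$ for affine $\ell$. Since $F$ is invariant under a compact open subgroup of $G(\A_f)$, these centres have bounded $u^p$.

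In particular $h$ has mean zero in $v$ and is supported where $u^p$ is bounded. Moreover, for some fixed integer $a_0\geq0$,
\begin{equation}\label{sector}
A_ah=h\ \text{ if }|w^p|\le p^{-a},\qquad A_ah=0\ \text{ if }|w^p|>p^{a_0-a},\qquad\|A_ah\|_2^2\ll\theta\|h\|_2^2.
\end{equation}
The last bound holds because the \emph{sector} $\{|w^p|\le p^{a_0-a}\}$ has $\gg1/\theta$ disjoint translates on which $h$ has the same norm. In sums over $u\in L$ we write $z=(u,P(u))$.

\begin{lemma}\label{fourth}
Let $g=(A_ah_N^\bF,A_{a+a_0}h_N^\bF)$ and $\eps>0$. Uniformly in $N$,
\[
\mu_N\Big(\Big|\sum_{u\ne u'}g(z)\otimes g(z')\Big|>\eps\Big)=o(\theta)\qquad(a\to\infty).
\]
\end{lemma}

\begin{proof}
Differentiating along real linear shears shows that $\|u_j^\infty\partial_vh_N^{F_0}\|_2\ll1$ for $F_0\in\cF_s$. As $F$ is a difference in $v^\infty$, we get $\|u_j^\infty h\|_2\ll1$. Also $\|\partial_{u_j}h\|_2\ll1$. So mollifying and truncating in $u^\infty$ changes $h$ by an arbitrarily small amount in $L^2$, uniformly in $N$. These operations preserve \eqref{sector}. Our sum equals $(\sum g)^{\otimes2}-\sum g^{\otimes2}$, so by Markov's inequality it suffices to treat the modified $h$.

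Write a component of $g$ as $N^{-k/2}\sum_{\tau\in\Q^\times}c(u,\tau)\psi_\tau(v)$, where the $\psi_\tau$ are the characters of $\A/\Q_N$. Let $b=b(u)$ be the least common multiple of the denominator of $u^f$ and a large fixed power of $p$. The orbit of $u^f$ under a fixed compact open subgroup of $\ASL_k(\A_f)$ has measure $\gg b^k$. By invariance and mollification,
\[
|c(u,\tau)|\le\gamma(\tau,b)\,b^{-k/2},\qquad\sum_{\tau,b}\gamma(\tau,b)^2\ll1 .
\]

We compute the second moment of our sum. Paired terms contribute $O(\theta^2)$. The only other terms come from four distinct collinear points $u_{(i)}=u_{(1)}+x_i(u_{(2)}-u_{(1)})$, with $x_i\in\Q$ and $\sum_i\tau_ix_i^j=0$ for $j=0,1,2$. Fix the $x_i$, the $\tau_i$ and the $b_i=b(u_{(i)})$. Let $m_i=b_i(1,x_i)$. Let $\Delta_{ij}\in\Z\setminus\{0\}$ be the determinant of $(m_i,m_j)$ in a basis of the lattice spanned by the $m_i$, and put
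\[
\|\Delta\|=\max(|\Delta_{12}\Delta_{34}|,|\Delta_{13}\Delta_{24}|,|\Delta_{14}\Delta_{23}|).
\]
By the formula for pairs, we need the measure of the set of $(u_{(1)},u_{(2)})$ for which all $b_iu_{(i)}^f$ are integral and all $u_{(i)}^\infty$ are bounded. A change of variables in $\mathrm{GL}_2(\Q)$ preserves adelic measure, so we may compute in the chosen basis. The finite part then has measure one. The real part has measure $\ll(b_ib_j/|\Delta_{ij}|)^k$ for each $i\ne j$, hence $\ll(b_1b_2b_3b_4/\|\Delta\|)^{k/2}$. Requiring the points to lie in the sector gains a factor $O(\theta)$ by translation invariance, and a factor $O_\Delta(\theta^2)$ for fixed $\Delta$.

The data $(\tau_1,b_1,\tau_2,b_2,\Delta)$ determine the remaining $x_i,b_i,\tau_i$. Using $2\gamma_1\gamma_2\gamma_3\gamma_4\le\gamma_1^2\gamma_2^2+\gamma_3^2\gamma_4^2$ and symmetry, the collinear terms total
\begin{equation}\label{collinear}
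\ll\theta\sup_{\tau_1,\tau_2}\sum_\Delta\|\Delta\|^{-k/2}\min(1,O_\Delta(\theta)),
\end{equation}
where $\Delta$ runs over the values that can occur with $\tau_1,\tau_2$. Evaluating the relation $\sum\tau_ib_i^{-2}m_i^{\otimes2}=0$ on the form $\det(\cdot,m_3)\det(\cdot,m_4)$ shows that $\Delta_{13}\Delta_{24}\Delta_{14}\Delta_{23}$ lies in the square class of $-\tau_1\tau_2$. If $\|\Delta\|\le X$, this leaves $O(X)$ values for the product. By the divisor bound and the identity $\Delta_{12}\Delta_{34}=\Delta_{13}\Delta_{24}-\Delta_{14}\Delta_{23}$, there are $O(X^{5/4})$ values of $\Delta$. Since $k/2>5/4$, the series in \eqref{collinear} converges uniformly, and \eqref{collinear} is $o(\theta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{detect}]
Let $\mathcal E_a$ be the open event that $A_a\bF$ and $A_{a+a_0}\bF$ are both at distance less than $2\rho$ from $h^\bF(0)$, while $\Xi$ has no point in $\cO$ with $|w^p|\le p^{-a}$. We first show that $\mu(\mathcal E_a)=o(\theta)$. It is enough to prove this for $\mu_N$, uniformly for large $N$.

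Let $F_u$ be the sum of the Fourier terms of $F$ with centre $u$. Then $F=\sum_uF_u$, the terms are orthogonal given $L$, and
\[
\|F\|^2=\int\|F_u\|_{L^2(\mu_N^z)}^2\,dz,\qquad\E^zF_u=h(z).
\]
Apply $A_a$ to $\sum_u(F_u-h(z))$. Averaging over $\ell_2$ removes all centres outside the sector. For $z$ in the sector and $\ell_1$ with coefficients in $p^{a_0-a}\Z_p$, the map $u_k\mapsto u_k+\ell_1(w)$ differs from one fixing $z$ by a translation which preserves $F$. So Lemma \ref{gap}(i) and the argument for \eqref{sector} give
\[
\Big\|A_aF-\sum_uA_ah(z)\Big\|^2\ll\eps_{a-a_0}^2\theta=o(\theta).
\]

Next, the sum of $|g(z)|^2$ over the points with $|g(z)|\le\eps$ has mean $O(\theta)$ and variance $O(\eps^2\theta)$. The probability that two points have $|g(z)|>\eps$ is $O_\eps(\theta^2)$. Together with Lemma \ref{fourth}, this shows that, outside an event of probability $O(\eps\theta)+o(\theta)$, the tensor $(\sum g)^{\otimes2}$ is within $O(\eps^{1/2})$ of $0$ or of $g(z)^{\otimes2}$ for a single point $z$. Thus $(A_a\bF,A_{a+a_0}\bF)$ is within $\rho$ of $0$ or of $\pm g(z)$, if $\eps$ is small.

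On $\mathcal E_a$ the first case is impossible. In the second, $A_{a+a_0}h_N^\bF(z)\ne0$, so $|w^p|\le p^{-a}$ and $A_ah_N^\bF(z)=h_N^\bF(z)$ by \eqref{sector}. Lemma \ref{separate} then puts $z$ in $\cO$, which is also impossible on $\mathcal E_a$. Hence $\mu(\mathcal E_a)=o(\theta)$.

Now take a grid in a compact set, with mesh $p^{-a-a_0}$ in $w^p$ and a fixed small mesh in the other coordinates. It has $O(1/\theta)$ points. Almost surely, for infinitely many $a$, no grid point $z_1$ has $\Xi-z_1\in\mathcal E_a$. This holds simultaneously for countably many compact sets and meshes. Let $z$ be detected. Moving $z$ to a nearest grid point changes the two averages by at most a small multiple of $\sup_aA_aC_\bF(\Xi-z)$, because $\bF$ is $\Zh^2$-invariant. So $\Xi$ has points arbitrarily close to $z+\cO$ whose $w^p$ is arbitrarily close to that of $z$. Local finiteness completes the proof.
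\end{proof}

From now on we keep only the points with $w^f\in\Zh^{k-1}$, and record them modulo $\Zh^2$.

\begin{cor}
We have $\cT=\Zh^2$.
\end{cor}

\begin{proof}
Let $\cO$ shrink to $\cT$ in Proposition \ref{detect}. Since $s$ is arbitrary, $\Xi$ modulo $\cT$ is determined by the restriction of $\Xi$ to any half-space $\{u_1^\infty>r\}$. By the definition of $\cT$, the position of a point $z$ within its $\cT$-coset is uniform given the restriction to $\{u_1^\infty>u_1^\infty(z)\}$. Hence, given $\Xi$ modulo $\cT$, these positions are independent and uniform. So replacing $e^{-f}$ by its average over $\cT$ does not change $h^F$ on $\A_f^2$.

The group $\cT$ is stable under multiplication of either coordinate by a positive integer. If $\cT\ne\Zh^2$, it therefore contains $\sigma^{-1}\Zh^2$, where $\sigma$ multiplies $u_k$ or $v$ by some prime. Each averaged functional then has the form $F'\circ\sigma$ with $F'\in\cF_0$, and $h^{F'\circ\sigma}(t)=h^{F'}(\sigma t)$. Thus $\sigma^{-1}\cT\subset\cT$, contradicting compactness.
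\end{proof}

We now fix $\cO=[-1,1]^{k+1}\times\Zh^{k+1}$, and the corresponding $\bF$ and $\rho$ with $s=0$.

\subsection{Joinings and Marks}

Write a point as $z=(y,t)$, with \emph{direction} and \emph{height}
\[
y=(u^\infty,w^f)\in Y=\R^k\times\Zh^{k-1},\qquad t=(v^\infty,u_k^f,v^f)\in T=\R\times(\A_f/\Zh)^2.
\]
For a function $x:Y\to T$, let $\Xi+x$ be the image of $\Xi$ under $(y,t)\mapsto(y,t+x(y))$. Let $W$ be the group of affine maps $\Zh^{k-1}\to\A_f^2$. Let $V\supset\cP_d$ be a finite-dimensional space of continuous real functions on $Y$ whose addition preserves $\mu$, and put $U=V\times W$.

The law $\mu$ is $U$-ergodic. Indeed, by Lemma \ref{moments}(i) the counts over long intervals of real heights obey a law of large numbers. So an invariant event $E$ has $\mu^z(E)=\mu(E)$ for almost all $z$, and this is $0$ or $1$ by \eqref{palmerg}.

By a \emph{joining} we mean an ergodic $U$-system carrying two equivariant processes $\Xi,\Xi'$ of law $\mu$. A \emph{mark} is a bounded $U$-invariant function $\beta$ of the state and of a point of one of the processes. Its Palm mean depends only on the direction and is denoted by $\langle\beta\rangle(y)$. Under the Palm measure at $z\in\Xi$, let $\cI$ be the $\sigma$-algebra generated by $z$ and all its marks.

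\begin{lemma}\label{marks}
Let $\chi(z,z')$ and $\Phi(z,z',\Xi)$ be bounded and measurable, with $(z,z')$ confined to a compact set on which $u^\infty\ne u'^\infty$. In any joining:

(i) The law of $\Xi$ given $\cI$ is $\mu^z$.

(ii) For a mark $\beta$ on $\Xi$ or on $\Xi'$, $\;\E^z[\sum_{z'}\chi(z,z')\beta(z')\mid\cI]=\int\chi(z,z')\langle\beta\rangle(y')\,dz'$.

(iii) For a mark $\beta$ on $\Xi$ with $\langle\beta\rangle=0$, $\;\E^z[\sum_{z'}\Phi(z,z',\Xi)\beta(z')\mid\cI]=0$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{palmerg}.

For (ii), let $\alpha,\beta\ge0$ be marks, and consider the $U$-invariant measure $\E\sum\alpha(z)\beta(z')\delta_{(z,z')}$ on $\{u^\infty\ne u'^\infty\}$. The group $V$ moves the two real heights independently. Averaging over them shows that the measure is at most a multiple of $dz\,dz'$. For almost all $(y,y')$, the group $W$ moves the two finite heights independently, so the measure is $T\times T$-invariant. Average both sums over large sets of heights. By the mean ergodic theorem the averages converge in $L^2$. The limits are $U$-invariant, hence constant. So the density is $\langle\alpha\rangle(y)\langle\beta\rangle(y')$, which gives (ii).

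For (iii), by (ii) we may subtract from $\Phi$ its mean under $\mu^{z,z'}$. We show that then
\[
\mathcal B:=\E\sum_{z\neq z'}\Phi(z,z',\Xi)\alpha(z)\beta(z')
\]
vanishes for all marks with $|\alpha|,|\beta|\le1$. By approximation in $L^1$ of the Campbell measure, we may assume that $\Phi$ is continuous, local, invariant under a compact open subgroup at $p$, and supported where $|w^p-w'^p|\gg1$, and that its Palm mean has $L^1$ norm less than $\eps$. It remains to prove $|\mathcal B|\le\eps$.

Put $n=p^{2a}$ and $J(z,z')=n^2\int_{K_a}\Phi(\omega z,\omega z',\omega\Xi)\,d\omega$. This kernel is bounded uniformly in $a$, and is supported on pairs from a region of measure $O(n)$. Since marks are invariant,
\[
|\mathcal B|\le\E\|J\|_\square,\qquad\|J\|_\square:=n^{-2}\max_{|\alpha|,|\beta|\le1}\Big|\sum J(z,z')\alpha(z)\beta(z')\Big|.
\]
This is a continuous function of $\Xi$ alone, so we may estimate its mean under $\mu_N$ as $N\to\infty$. Define $J^*$ like $J$, using $\Phi^*-\mu_N^{z,z'}(\Phi)$ in place of $\Phi$. Lemmas \ref{gap}(ii) and \ref{moments}(i), with dominated convergence, give $\E\,n^{-2}\sum|J-J^*|\le\eps+o(1)$ as $N\to\infty$ and then $a\to\infty$.

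As for quasi-random graphs \cite{CGW}, two applications of Cauchy--Schwarz control $\|J^*\|_\square^4$ by
\[
n^{-4}\sum J^*(z_1,z_2)J^*(z_3,z_2)J^*(z_3,z_4)J^*(z_1,z_4).
\]
Each factor is a mean-zero function of the restriction of $P$ to one side of a quadrilateral. If the four vertices are affinely independent, then polynomials on the sides which agree at the vertices extend to a polynomial of the same degree, as one sees in barycentric coordinates. So the four restrictions are independent given $L$ and the vertex values, and the term has mean zero. Given $L$, distinct but affinely dependent quadruples contribute $o(1)$ as $N\to\infty$, as in Lemma \ref{moments}, and repeated points contribute $O(1/n)$. Hence $\|J^*\|_\square\to0$ in probability, and in mean by uniform integrability.
\end{proof}

\section{Rigidity}\label{rigidity}

\subsection{Joinings Close to the Diagonal}

In this section $u$ and $v$ denote real components. By Lemma \ref{onesided} and the decay of $h^F$, we can fix $F\in\cF_0$ such that the function $\Psi(v)=\E^{(0,v)}F$ has $\Psi'(0)\ne0$. If the real heights are displaced by amounts $\epsilon(z)\in[-2,2]$, then
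\begin{equation}\label{taylor}
F(\Xi+\epsilon)=F(\Xi)-F(\Xi)\sum\partial_vf(z)\epsilon(z)+O\Big(\sum\epsilon(z)^2\Big),
\end{equation}
with sums over a fixed compact set. This holds because $(\partial_vf)^2\ll f$ and $xe^{-x}$ is bounded for $x\ge0$.

Let $B\subset\R^k$ be a large ball and $Y_B=B\times\Zh^{k-1}$. The windows of $F$ and $\bF$ lie in an open half-space. So for each $u\in B$ one of finitely many real rotations, followed by translation by $u$, carries them into $B$. For $z$ over $Y_B$, let $F_z$ and $\bF_z$ be the functionals so rotated and then translated by $z$. Call a bounded measurable $\phi:Y_B\to\R$ a \emph{symmetry} if $\Xi+\phi$ and $\Xi$ have the same law over $Y_B$.

\begin{lemma}\label{symmetries}
For large $B$ there are integers $M$ and $D\ge2$, and a space $V\supset\cP_d$ of functions on $Y$ preserving $\mu$, with the following properties. Each element of $V$ is a polynomial in $u$ depending only on $w^f$ modulo $M$. On each residue class these polynomials form $\cP_D$. Every symmetry of sufficiently small supremum norm lies in $V$.
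\end{lemma}

\begin{proof}
A symmetry satisfies $\Psi(\phi(y))=\E^zF_z(\Xi+\phi)$. By \eqref{taylor}, for $\|\phi\|_\infty\le1$,
\begin{equation}\label{linear}
\|\Psi'(0)\phi-\mathcal K\phi\|_2\ll\|\phi\|_\infty\|\phi\|_2,
\end{equation}
where $\mathcal K$ is an integral operator on $Y_B$ with bounded kernel. Let $V$ be the space of $\phi$ all of whose real multiples are symmetries. It lies in $\ker(\Psi'(0)-\mathcal K)$, so it is finite-dimensional.

Suppose that symmetries $\phi_j\notin V$ tend uniformly to $0$. Symmetries form a group, so we may take $\phi_j\perp V$. By \eqref{linear} and compactness of $\mathcal K$, a subsequence of $\phi_j/\|\phi_j\|_2$ converges in $L^2$ to a bounded unit vector $\phi\perp V$. Each real multiple of $\phi$ is a limit of integer multiples of the $\phi_j$. Hence $\phi\in V$, a contradiction.

The profinite group $\Zh^{k-1}$ acts continuously on $V$ by translation, so through a finite quotient. This gives $M$. For $g\in\SL_k(\R)$ and a positive integer $m$, consider the product of the scalar $1/m\in\Q^\times$ with $g$ at the real place and with $\mathrm{diag}(mM,\dots,mM,(mM)^{1-k})$ at the finite places. It preserves $\mu$, and moves $F$ to a $\Zh^2$-invariant functional whose window has $w^f\equiv0\pmod M$. The analogue of \eqref{linear} for this functional shows that, on each residue class, $\phi\in V$ satisfies
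\[
\int\phi(u+g\xi/m)\,d\nu(\xi)=0
\]
wherever the window fits in $B$. Here $\nu$ is $\Psi'(0)\delta_0$ minus a fixed bounded function of compact support. Let $r$ be the least degree of a form not annihilated by $\nu$. Mollify $\phi$ and let $m\to\infty$. Then $\nu$ annihilates the $\SL_k(\R)$-orbit of the $r$-th Taylor term of $\phi$. By irreducibility that term vanishes, so $\phi$ is a polynomial.

As $B$ grows, these spaces of polynomials decrease, and so they stabilise. The stable space preserves $\mu$ on all of $Y$ and is $\ASL_k(\R)$-invariant. Its restriction to a residue class is therefore some $\cP_D$ with $D\ge d$.
\end{proof}

Fix this $B$ and this $V$.

\begin{prop}\label{local}
There is $\delta_0>0$ with the following property. In a joining, call a point of $\Xi$ over $Y_B$ unmatched if no point of $\Xi'$ has the same direction, the same finite height, and real height within $\delta_0$. If the unmatched points have intensity at most $\delta_0$ per unit height, then $\Xi'=\Xi+\phi$ over $Y_B$ for some $\phi\in V$.
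\end{prop}

\begin{proof}
The points of $\Xi'$ left over have the same intensity. By Lemma \ref{marks}(ii),
\begin{equation}\label{close}
\E^z\big[\,|\bF_z(\Xi)-\bF_z(\Xi')|\bigm|\cI\,\big]\ll\delta_0 .
\end{equation}
The same bound holds, uniformly, for $F_z$ and its translates in $v$.

Let $\delta_0$ be small. By \eqref{palmerg} and \eqref{close}, with positive conditional probability $\Xi'$ detects $z$ for the rotated $\bF$. In that case, by Proposition \ref{detect}, it has a point $z'$ with the same $w^p$ and the same finite height. There is at most one point with this $w^p$, and its existence is a mark, so it exists almost surely. Its direction $y'$ is $\cI$-measurable. The conditional law of its height is invariant under adding $x(y')$, for all $x\in U$ with $x(y)=0$. If $y'\ne y$ these shifts form a non-compact group, which is impossible. So $y'=y$, the difference of heights is $\cI$-measurable, and the finite heights agree almost surely.

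Let $\Delta(z)=v'-v$. Since $\Xi$ and $\Xi'$ have equal intensities, $\Xi'=\Xi+\Delta$ over $Y_B$. By \eqref{palmerg} for $\Xi'$,
\[
\E^z[F_z(\Xi')\mid\cI]=\Psi(\Delta(z)),
\]
and similarly for translates of $F_z$. So $\sup_v|\Psi(v+\Delta(z))-\Psi(v)|\ll\delta_0$. As $\Psi$ is non-constant and has a limit at infinity, $\|\Delta\|_\infty\to0$ when $\delta_0\to0$.

Put $\phi=\langle\Delta\rangle$ and $\sigma^2=\int_{Y_B}\langle(\Delta-\phi)^2\rangle$. Expand $F_z(\Xi')$ around $\Xi+\phi$ by \eqref{taylor}. Applying parts (i), (iii) and (ii) of Lemma \ref{marks} to the three terms gives
\[
\Psi(\Delta(z))=\E^zF_z(\Xi+\phi)+O(\sigma^2).
\]
The first term on the right depends only on $y$. Since $\Psi'(0)\ne0$, we get $\sigma\ll\sigma^2$. For small $\delta_0$ this forces $\sigma=0$. Then $\phi$ is a small symmetry, so $\phi\in V$.
\end{proof}

\subsection{From One Scale to the Next}

Fix a Euclidean norm on $V$, and put $\|y\|=\sup_{|x|\le1}|x(y)|$. Let $W_0\subset W$ be the maps with coefficients in $\Zh$. Let $Q$ be a factorial divisible by $M$, let $R$ be large, and put $n=RQ^2$. We consider only \emph{locations} $x=(x^\infty,x^f)\in V\times Q^{-1}W_0$ and points with finite height $t^f\in Q^{-1}\Zh^2$. Their rescaled coordinates are
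\[
\bar x=(x^\infty/R,\,Qx^f)\in V\times W_0,\qquad\bar z=(y,\,v/R,\,Qt^f)\in Y\times\R\times\Zh^2,
\]
the last entry being defined modulo $Q$. The \emph{label} of a point is $(w^f,Qt^f)$ modulo $Q$, and its \emph{colour} is the label modulo $M$. Let $\Xi[R]$ be the set of points over $Y_B$ with $|v|\le R\|y\|$.

Two points are \emph{$\delta$-partners} if they have the same label, $|u-u'|\le\delta/R$ and $|v-v'|\le\delta$. We say that $\Xi$ is \emph{$\delta$-close} to $\Xi'$ at scale $R$ if all but $\delta n$ points of $\Xi[R]$ have a $\delta$-partner in $\Xi'$.

The group $\mathrm{GL}_{k+1}(\R)\ltimes\cP_D$ acts affinely on $\cP_D=\mathrm{Sym}^D\cP_1$. Identify $(u,v)$ with the hyperplane $\{q\in\cP_D:v+q(u)=0\}$. Then elements with linear part near the identity act on the points with $u$ in a large ball. Consider tuples $g$ of group elements, one for each colour. For $\omega\in W_0$, let $g_\omega$ act on the polynomial attached to the residue class $r$ by the entry of colour $(r,-\omega(r))$. Let $\cN$ be the Lie group of tuples such that every $g_\omega$ preserves $V$. An element with linear part near the identity acts on configurations colour by colour, keeping the labels and discarding points with very large $u$.

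Let $Q_i,R_i\to\infty$; we usually omit the index on $Q$, $R$ and $n$. A sequence of configurations $\Xi_i$ is \emph{generic} if the following hold.
\begin{itemize}
\item[(G1)] For a uniform location with $|x^\infty|\le3R$, the law of $\Xi_i+x$ tends to $\mu$, and second moments of counts converge.
\item[(G2)] $n^{-1}\sum_z\delta_{\bar z}$ tends to Haar measure, and each label occurs $O(RQ^{1-k})$ times in $\Xi_i[3R]$.
\item[(G3)] Among the points with $\bar z$ in any fixed compact set, only $o(n)$ have another of the same colour with $|u-u'|\le R^{-3/5}$.
\end{itemize}

Given two generic sequences, choose $x$ uniformly with $|x^\infty|\le2R$. Record $\bar x$ and $(\Xi_i+x,\Xi_i'+x)$, together with any bounded weights attached to the points. We call a subsequential limit in law a \emph{local limit}. The sets of locations are F\o lner sets, so the limit is $U$-invariant, with $\bar x$ fixed by $U$. By (G1) and ergodicity of $\mu$, almost all its ergodic components are joinings, in which the weights are marks.

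\begin{lemma}\label{average}
Let $\alpha$ be bounded weights on $\Xi_i$, with $n^{-1}\sum\alpha(z)\delta_{\bar z}\to\bar\alpha\,d\bar z$. In almost every ergodic component of a local limit, $\langle\alpha\rangle(y)=\bar\alpha(y,-\bar x(y))$ for almost all $y\in Y_B$.
\end{lemma}

\begin{proof}
The operator $\mathcal R\varrho(\omega)=\int\varrho(w,-\omega(w))\,dw$ from $L^2(\Zh^{k+1})$ to $L^2(W_0)$ is compact. Indeed, it sends the characters $(\xi,\tau)\in(\Q/\Z)^{k-1}\times(\Q/\Z)^2$ to orthogonal functions. These vanish unless the order of $\xi$ divides that of $\tau$, and have squared norm at most $\mathrm{ord}(\tau)^{1-k}$.

Let $\chi$ be a bump function on $T$ of integral one, supported at finite height $0$. For continuous $\varphi$ supported in one residue class of $Y_B$, put
\[
Z_\varphi(x)=\sum_z\alpha(z)\varphi(y)\chi(t+x(y)),\qquad\bar Z_\varphi(\bar x)=\int\varphi(y)\bar\alpha(y,-\bar x(y))\,dy.
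\]
Suppose that $\varphi,\varphi'$ have disjoint supports in $u$. Average $Z_\varphi Z_{\varphi'}$ against a continuous product test function $\vartheta_\infty(\bar x^\infty)\vartheta_f(\bar x^f)$. For each pair of points, the real integral is $R^{-2}$ times a continuous function of $(u,v/R,u',v'/R)$, up to $o(R^{-2})$. Approximate this function uniformly by sums of products. Each resulting term is $\int\vartheta_f\,\mathcal R\varrho_i\,\mathcal R\varrho_i'$, where $\varrho_i,\varrho_i'$ are weighted densities of labels. These are bounded by (G2) and converge weakly. By compactness of $\mathcal R$, the limit is the average of $\bar Z_\varphi\bar Z_{\varphi'}$ against the test function. The same is true, more simply, for $Z_\varphi$ alone.

By Lemma \ref{marks}(ii), it follows that given $\bar x$ the random function $\langle\alpha\rangle$ has the stated mean, and that its covariance vanishes off the null set $\{u=u'\}$.
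\end{proof}

The next lemma describes the ways in which two configurations can separate. It fails for $D=1$.

\begin{lemma}\label{affine}
Let $c$ map the product of a ball in $V$ with $W_0$ into $V$. Suppose that, for bounded measurable $\bar\alpha,\bar\beta$ and almost all $\bar x$ and $y\in Y_B$,
\begin{equation}\label{drift}
c(\bar x)(y)=\bar\alpha(y,-\bar x(y))+\bar\beta(y,-\bar x(y))\cdot\nabla_u\bar x^\infty(y).
\end{equation}
Then $c(\bar x)=\zeta_{\bar x^f}\bar x^\infty$ almost everywhere, for some $\zeta$ in the Lie algebra of $\cN$.
\end{lemma}

\begin{proof}
Let $c_r\in\cP_D$ be the component of $c$ on the residue class $r$. It is unchanged on adding to $\bar x^f$ a map which vanishes at some $w\equiv r$. (This holds for almost all $w$, hence for all by continuity of translation in $L^1$.) These maps generate $\{\omega:\omega(r)\equiv0\bmod M\}$. So $c_r$ depends only on the colour $(r,-\bar x^f(r))$ and on the component $q\in\cP_D$ of $\bar x^\infty$.

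Fix the colour and mollify in $q$. By \eqref{drift}, the second derivative of $c_r$ at a given $q$ has the form
\[
(q_1,q_2)\longmapsto a\,q_1q_2+b\cdot\nabla(q_1q_2),
\]
where $a,b$ are functions of $u$. Taking $q_1=1$ and $q_2$ affine shows that they are polynomials. Now take $q_1=q_2=\ell^D$ with $\ell$ affine and non-constant. Then $\ell^{2D-1}(a\ell+2Db\cdot\nabla\ell)$ has degree at most $D<2D-1$, so it vanishes. Hence $a=b=0$, and $c_r$ is affine in $q$.

Its linear part has the form $q\mapsto aq+b\cdot\nabla q$ with new polynomials $a,b$. Taking $q=\ell^D$ shows that $\ell\mapsto a\ell+Db\cdot\nabla\ell$ maps $\cP_1$ to itself. The powers $\ell^D$ span $\cP_D$, so the linear part comes from $\mathfrak{gl}_{k+1}$. As $c$ takes values in $V$, the resulting tuple is tangent to $\cN$.
\end{proof}

\begin{prop}\label{step}
There are $\delta,\eta,C>0$ with the following property. Let $\Xi_i,\Xi_i'$ be generic, with $\Xi_i$ $\delta$-close to $\Xi_i'$ at scale $R_i$. Then along a subsequence $\Xi_i$ is $\delta$-close to $g_i\Xi_i'$ at scale $(1+\eta)R_i$, where $g_i\in\cN$ has linear part within $C/R_i$ of the identity and translation part at most $C$.
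\end{prop}

\begin{proof}
We pass to subsequences freely. We may assume that $\delta_0$ is less than half the measure of a residue class in $Y_B$. The \emph{disc} of $z\in\Xi_i[(1+\eta)R]$ is the set of locations with $t+x(y)=0$ and $|x^\infty|\le(1+2\eta)R$.

\emph{Step 1: Proposition \ref{local} applies on most of every disc.}
Let $\bar\gamma\le1$ be the limiting density of the points with no $\delta$-partner. By Lemma \ref{average}, their intensity at $\bar x$ in the local limit is $\int_{Y_B}\bar\gamma(y,-\bar x(y))\,dy$. Call $\bar x$ \emph{good} if this is at most $\delta_0$.

For a unit vector $x\in V$, the equality $|x(y)|=\|y\|$ holds only on a null set of $y$. So for small $\eta$, the directions with $|\bar x^\infty(y)|>\|y\|$ have measure at most $\delta_0/2$ whenever $|\bar x^\infty|\le1+2\eta$. The other directions see only a part of $\bar\gamma$ of total mass at most $\delta$. If $\bar x$ is uniform on a disc, then $\bar x(y')$ has bounded density for $y'$ outside a set of arbitrarily small measure, uniformly in the disc. Hence the mean contribution of this part on a disc tends to $0$ with $\delta$. Choose $\delta$ so small that nine tenths of every disc are good.

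At all our locations, $\delta$-partners differ in real height by $O(\delta)$. So for small $\delta$, Proposition \ref{local} gives $\Xi'=\Xi+\phi$ with $\phi\in V$ at almost every good location. Here $\phi=O(\delta)$ outside a set of measure $\delta_0$, hence on all of $Y_B$.

\emph{Step 2: almost all points have partners.}
Consider the pairs $(z,z')\in\Xi_i\times\Xi_i'$ of equal colour with $|u-u'|>R^{-2/3}$. Moving $x^\infty$ by $O(R^{2/3})=o(R)$, we can change the real height of $z'+x$ by any fixed amount while keeping that of $z+x$. So the limiting intensity measure of these pairs, jointly with $\bar x$, is invariant under translating the real height of $z'$. Over good locations, its part on $\{y=y'\in Y_B\}$ has bounded height difference by Step 1. That part therefore vanishes.

Thus, for all but $o(n)$ points $z\in\Xi_i[(1+\eta)R]$, the following holds at four fifths of the locations in the disc. Some $z'\in\Xi'_i$ has the same colour, satisfies $|u-u'|\le R^{-2/3}$, and at that location has finite height $0$ and real height $O(\delta)$. By (G3) we may assume that it is always the same $z'$.

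A proper subgroup has index at least two, so the finite heights agree on the whole disc. This means that $z$ and $z'$ have the same label. The affine function $v'+x^\infty(y')$ is $O(\delta)$ on most of the disc, hence on all of it. In particular the weights $\alpha=v'-v$ and $\beta=R(u'-u)$ are bounded. We set them equal to $0$ at the exceptional points.

\emph{Step 3: the displacement can be corrected.}
Now let $|\bar x^\infty|<1+\eta$. In the local limit every point over $Y_B$ is matched, with displacement $\alpha+\beta\cdot\nabla_u\bar x^\infty(y)=O(\delta)$. By Proposition \ref{local}, on each ergodic component this displacement is an element of $V$. By Lemma \ref{average}, that element is a function $c(\bar x)$ of the location and satisfies \eqref{drift}. Take $\zeta$ from Lemma \ref{affine}; it is $O(1)$. Divide its linear part by $R$ and exponentiate. This gives $g_i\in\cN$ with
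\[
(g_i)_{\bar x^f}\,x^\infty=x^\infty+c(\bar x)+o(1).
\]
For all but $o(n)$ points $z$, the affine functions $v'+x^\infty(y')$ and $v+((g_i)_{\bar x^f}x^\infty)(y)$ therefore agree up to $o(1)$ on the part of the disc with $|x^\infty|<(1+\eta)R$. Apart from an arbitrarily small proportion of the points, this part has radius $\gg R$. So $z$ and $g_iz'$ are $o(1)$-partners for all but $o(n)$ points.
\end{proof}

\subsection{Iteration and Conclusions}

\begin{theorem}[Main Theorem, adelic form]\label{adelic}
As $N\to\infty$, $\mu_N$ converges to the Poisson process on $\A^{k+1}$ whose intensity is Haar measure.
\end{theorem}

\begin{proof}
We continue to assume that a limit $\mu$ is not Poisson.

For each $Q$ we can choose $R_Q$ and a set $\Gamma_Q$ with $\mu(\Gamma_Q)>1/2$ as follows. Whenever $Q\to\infty$, $R\ge R_Q$ and $\Xi\in\Gamma_Q$, conditions (G1)--(G3) hold, even with a larger ball $B$, with $4R$ for $3R$, and with $R^{-1/2}$ for $R^{-3/5}$. For (G1), use the pointwise ergodic theorem for $V$, reverse martingale convergence for the groups $Q^{-1}W_0$, and ergodicity. For (G2) and (G3), use Lemma \ref{moments}(i) and the Borel--Cantelli lemma, noting that the expected number of pairs in (G3) is $O_Q(R^{2-k/2})$. Egorov's theorem gives the uniformity.

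Call $g\in\cN$ \emph{admissible} if its linear part is within $1/Q$ of the identity and its translation part is at most $R/Q$. The sequences $g\Xi$ with $g$ admissible are also generic. Indeed, $g\Xi$ seen from the location $gx$ is a vanishingly small deformation of $\Xi$ seen from $x$.

By Proposition \ref{step}, some fixed $Q$ has the following property. If $\Xi,\Xi'\in\Gamma_Q$, $R\ge R_Q$, $g$ is admissible, and $\Xi$ is $\delta$-close to $g\Xi'$ at scale $R$, then $\Xi$ is $\delta$-close to $g'g\Xi'$ at scale $(1+\eta)R$, with $g'$ bounded as in that proposition. Otherwise, counterexamples with $Q\to\infty$ would form generic sequences violating it.

Let $\Xi,\Xi'$ be independent with law $\mu$, and fix a large $R_0$. Partition the configurations into countably many classes, any two members of one class being $\delta$-close at scale $R_0$. With positive probability, $\Xi$ and $\Xi'$ lie in $\Gamma_Q$ and in the same class. On this event we iterate over the scales $R=(1+\eta)^mR_0$. The linear parts of the corrections accumulate to $O(1/R_0)$ and the translation parts to $O(m)$, so admissibility is never lost. Hence at every such scale $\Xi$ is $\delta$-close to some $g\Xi'$, where $g$ has linear part near the identity and translation part $O(\log R)$.

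Put $j=k+3\le\dim\cP_2$. On this event, $\gg R$ points of $\Xi[R]$ of one colour have partners. Their components $u$ lie in an equidistributed set. So $\gg R^j$ of their $j$-tuples belong to a fixed compact part of the open set in Lemma \ref{moments}(ii), a condition on $u$ alone. Round the relevant entry of $g$, to accuracy $1/R$ in the linear part and $1$ in the translation part. This leaves $R^{(k+1)^2}(\log R)^{O(1)}$ choices.

Condition on $\Xi'\in\Gamma_Q$. It has $O(R^j)$ relevant $j$-tuples. Each tuple and each rounded $g$ confine the corresponding tuple of $\Xi$ to $j$ boxes of measure $O(R^{-k})$. By Lemma \ref{moments}(ii) and Markov's inequality, the event has probability
\[
\ll R^{(k+1)^2-k(k+3)}(\log R)^{O(1)}=R^{1-k}(\log R)^{O(1)}.
\]
This tends to $0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By strong approximation, the points of $\Xi$ with finite part in $\Zh^{k+1}$ have real parts
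\[
\big((A\bn+b)/N,\ N^k(P(\bn)+m)\big),\qquad(\bn,m)\in\Z^{k+1}.
\]
Here $\xi=(A,b,P)$ is uniform in a fundamental domain for $G(\Z)$, which we choose so that $A$ can be any matrix near the identity. By Theorem \ref{adelic} this process tends to a Poisson process. A fixed translation of $v$ changes $P$ by $O(N^{-k})$. So any joint limit of $\xi$ and the process is invariant under translations of $v$ which fix $\xi$. The Poisson process is ergodic under these translations, so the limit is a product. Hence the convergence holds for every absolutely continuous law of $\xi$. Give $P$ the required law modulo integer coefficients, and let $A$ lie in a shrinking neighbourhood of the identity. The effect on a continuous linear statistic of replacing $(A,b)$ by $(I,0)$ then tends to zero in mean, uniformly for large $N$.
\end{proof}

\section{Applications}\label{applications}

\subsection{The Gap Distribution}

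\begin{proof}[Proof of Corollary \ref{gaps}]
Convergence in probability passes to absolutely continuous laws, so we may take the coefficients of $P$ uniform modulo one. The quantity
\[
E_N(s)=\frac1K\sum_j\max(s_j-s,0)
\]
is the measure of the set of $c\in\R/\Z$ for which $[c,c+s/K]$ contains none of the $K$ points. It is thus the average, over a full period of translations in $v$, of the indicator that $\mathcal X_N(P)$ misses $\Omega\times[0,sN^k/K]$. By stationarity, $\E|E_N(s)-e^{-s}|$ is at most the corresponding error for the average over translations in a fixed interval $[0,X]$. By Theorem \ref{main} and ergodicity of the Poisson process, that error tends to $0$ as $N\to\infty$ and then $X\to\infty$. So $E_N(s)\to e^{-s}$ in probability for every $s$. The functions $E_N$ are convex, so their right derivatives $-\frac1K\#\{j:s_j>s\}$ converge in probability as well.
\end{proof}

\subsection{Quasi-Energies of Flat Tori}

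A free particle on a flat $k$-torus with Aharonov--Bohm flux $\alpha\in\R^k$ has energy levels $q(\bn-\alpha)$, where $q$ is a positive definite quadratic form. Its propagator at time $2\pi$ has eigenvalues $e^{-2\pi iq(\bn-\alpha)}$, and the smoothed trace of the propagator is a theta sum.

\begin{cor}
Let $k\ge3$, and let $(q,\alpha)$ have an absolutely continuous law. Then the gap distribution of the quasi-energies $q(\bn-\alpha)$ modulo one, $\bn\in N\Omega$, converges in probability to the exponential distribution.
\end{cor}

\begin{proof}
The map from $(q,\alpha)$ to the non-constant coefficients of $q(\,\cdot-\alpha)$ is a diffeomorphism onto an open set. The gaps do not depend on the constant coefficient, so Corollary \ref{gaps} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BT} M.~V. Berry and M. Tabor, Level clustering in the regular spectrum, \emph{Proc. Roy. Soc. London A} 356 (1977).
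\bibitem{BL} V. Blomer and J. Li, Correlations of values of random diagonal forms, arXiv:2211.02469.
\bibitem{CO} F. Cellarosi and T. Osman, Bounds for smooth theta sums with rational parameters, arXiv:2306.11119.
\bibitem{CGW} F. Chung, R. Graham and R. Wilson, Quasi-random graphs, \emph{Combinatorica} 9 (1989).
\bibitem{C} L. Clozel, D\'emonstration de la conjecture $\tau$, \emph{Invent. Math.} 151 (2003).
\bibitem{FM} M. Fr\k{a}czyk and S. Machado, $\ASL_n(\Z)$ invariant random subsets of $\Z^n$, arXiv:2605.16921.
\bibitem{F} H. Furstenberg, A note on Borel's density theorem, \emph{Proc. Amer. Math. Soc.} 55 (1976).
\bibitem{GMO} J. Griffin, J. Marklof and T. Osman, Limit laws for Siegel theta sums, arXiv:2611.34514.
\bibitem{HK} E.~F. Harding and D.~G. Kendall (eds.), \emph{Stochastic Geometry}, Wiley, 1974.
\bibitem{HM} R. Howe and C. Moore, Asymptotic properties of unitary representations, \emph{J. Funct. Anal.} 32 (1979).
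\bibitem{K} O. Kallenberg, A counterexample to R. Davidson's conjecture on line processes, \emph{Math. Proc. Cambridge Philos. Soc.} 82 (1977).
\bibitem{LRT} C. Lutsko, N. Rome and N. Technau, Poissonian correlations of $\alpha n^d$ mod $1$, arXiv:2605.06974.
\bibitem{Maj} P. Major, Poisson law for the number of lattice points in a random strip with finite area, \emph{Probab. Theory Related Fields} 92 (1992).
\bibitem{M99} J. Marklof, Limit theorems for theta sums, \emph{Duke Math. J.} 97 (1999).
\bibitem{M00} J. Marklof, The $n$-point correlations between values of a linear form, \emph{Ergodic Theory Dynam. Systems} 20 (2000).
\bibitem{M03} J. Marklof, Pair correlation densities of inhomogeneous quadratic forms, \emph{Ann. of Math.} 158 (2003).
\bibitem{MY} J. Marklof and N. Yesha, Pair correlation for quadratic polynomials mod 1, \emph{Compos. Math.} 154 (2018).
\bibitem{P} A. Pellegrinotti, Evidence for the Poisson distribution for quasi-energies in the quantum kicked-rotator model, \emph{J. Stat. Phys.} 53 (1988).
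\bibitem{R} M. Ratner, Horocycle flows, joinings and rigidity of products, \emph{Ann. of Math.} 118 (1983).
\bibitem{RS} Z. Rudnick and P. Sarnak, The pair correlation function of fractional parts of polynomials, \emph{Comm. Math. Phys.} 194 (1998).
\bibitem{RSZ} Z. Rudnick, P. Sarnak and A. Zaharescu, The distribution of spacings between the fractional parts of $n^2\alpha$, \emph{Invent. Math.} 145 (2001).
\bibitem{S} Ya.~G. Sinai, The absence of the Poisson distribution for spacings between quasi-energies in the quantum kicked-rotator model, \emph{Physica D} 33 (1988).
\bibitem{V} J. VanderKam, Correlations of eigenvalues on multi-dimensional flat tori, \emph{Comm. Math. Phys.} 210 (2000).
\bibitem{W} A. Weil, \emph{Adeles and Algebraic Groups}, Birkh\"auser, 1982.
\end{thebibliography}

\end{document}
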